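\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbf F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\title{Exponential equations in automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an exponential equation with $k$ variables over $\Aut(F_n)$ or $\Out(F_n)$. We prove that the solution set of $E$ is a finite union of cosets of subgroups of $\Z^k$, and that these cosets can be computed. No assumption is made on the coefficients. In particular, the knapsack problem is decidable in these groups. We also prove that every virtually solvable subgroup of $\Aut(F_n)$ is orbit decidable, which answers a question of Bogopolski, Martino and Ventura.
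\end{abstract}

\maketitle

\section{Introduction}

Myasnikov, Nikolaev and Ushakov \cite{MNU} carried the knapsack problem over to arbitrary groups and solved it in hyperbolic groups. The solution sets of the corresponding equations have since been described for hyperbolic groups \cite{Lohrey} and for graph products \cite{FLZ}, while solvability is undecidable in some nilpotent groups \cite{KLZ}. Bier and Bogopolski \cite{BB1,BB2} took up the acylindrically hyperbolic case. Their methods control the exponents of loxodromic elements and leave those of elliptic elements open. We give a complete answer for one of the principal examples, the group $\Out(F_n)$, and also for $\Aut(F_n)$.

\begin{definition}
Given elements $a_i,g_i$ of a group $G$, we call
\begin{equation}\label{main}
a_1g_1^{x_1}a_2g_2^{x_2}\dots a_kg_k^{x_k}=1
\end{equation}
an {\it exponential equation} over $G$ in the integer unknowns $x_1,\dots,x_k$. A subset of $\Z^k$ is {\it $\Z$-semilinear} if it is a finite union of cosets of subgroups.
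\end{definition}

Our main result, Theorem A in Section 7, concerns the action of the left side of \eqref{main} on tuples of words. Its most important special case is the following.

\medskip\noindent
{\bf Theorem A$'$.} {\it The solution set of every exponential equation over $\Aut(F_n)$ or $\Out(F_n)$ is $\Z$-semilinear. There is an algorithm which, given $n$ and the equation, writes this set as a finite union of cosets.}

\medskip\noindent
{\bf Corollary B.} {\it Over $\Aut(F_n)$ and $\Out(F_n)$, it is decidable whether a finite system of exponential equations and inequations, with repeated variables allowed, has a solution in integers, and whether it has one in nonnegative integers. In particular, the knapsack problem is decidable in these groups and in all their finitely generated subgroups.}

\medskip
A subgroup $A\leqslant\Aut(F_n)$ is {\it orbit decidable} if one can decide, given $u,v\in F_n$, whether some element of $A$ takes $u$ to a conjugate of $v$. The next statement answers Question 5 of Bogopolski, Martino and Ventura \cite{BMV}.

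\medskip\noindent
{\bf Corollary C.} {\it Every virtually solvable subgroup of $\Aut(F_n)$ is orbit decidable.}

\begin{remark}
The paper \cite{BB1} bounds the loxodromic components of some solution of \eqref{main}. The paper \cite{BB2} reduces \eqref{main} to equations over virtually cyclic subgroups and equations with elliptic $g_i$, and in a relatively hyperbolic group it reduces the latter to the peripheral subgroups. This does not apply to $\Out(F_n)$ for $n\geqslant3$, since that group is not relatively hyperbolic \cite{BDM}. The case $k=1$ of Theorem A is essentially a theorem of Brinkmann \cite{Br}.
\end{remark}

\begin{remark}
Theorem A$'$ fails for the quotient $GL_n(\Z)$ of $\Out(F_n)$ when $n\geqslant 3$. If $a,b$ generate the Heisenberg group and $c=aba^{-1}b^{-1}$, then the solutions of $a^{x_1}b^{x_2}a^{x_3}b^{x_4}c^{x_5}=1$ are the tuples $(x,y,-x,-y,-xy)$. By \cite{KLZ}, Corollary B fails as well for large $n$.
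\end{remark}

In the proof we let the exponents range over a nonstandard model $M$ of the integers. We show that every additive map $\sigma$ of $M$ with $\sigma(1)=1$ takes solutions to solutions; the theorem then follows by compactness. To this end we extend $\sigma$ to a homomorphism defined on a group of words of infinite length. This group is built from $F_n$ by a tower of amalgamations (Section 3). It has to contain powers $a^t$, products such as $(ba)(ba^2)\cdots(ba^t)$, and iterates of words under exponentially growing automorphisms. The main work is a dichotomy: each such family either can be expressed through earlier families, or overlaps with them so little that it can be adjoined freely (Sections 4--6).

Adjoining the powers $a^t$ goes back to Lyndon \cite{Ly}. The trees in Section 3 imitate Guirardel's skeleton of a transverse covering \cite{Gui}. The induction over point stabilizers of an attracting tree follows \cite{GJLL}, and the counting in Lemma \ref{transverse} is a growth argument of the kind used for systems of isometries in \cite{GLP}.

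Our algorithm is a search for a formal proof and comes with no estimate of its running time.

\medskip\noindent
{\bf Problem.} Does the knapsack problem for $\Out(F_n)$ belong to NP?

\section{Definitions and preliminary statements}

\subsection{General notation}
Let $F$ be a free group of finite rank at least 2 with a fixed basis. Let ZC be Zermelo set theory with choice. It is recursively axiomatized, and its arithmetical theorems are true, since $V_{\omega+\omega}$ is a model.

We fix an $\aleph_1$-saturated model of ZC. Let $M$ be its ring of integers and $\FF$ its free group on the basis of $F$, so that $\Z\subset M$ and $F\subset\FF$. Objects of the model are called {\it internal}. A countable union of internal sets is {\it $\sigma$-internal}. The words {\it finite}, {\it countable} and {\it generated} keep their ordinary meaning. Elements of $M\setminus\Z$ are {\it infinite}, and cosets of $\Z$ in $M$ are {\it galaxies}. We use {\it overspill}: an internal set containing all large $n\in\N$ contains all sufficiently small positive infinite $n$, and conversely.

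Elementary facts on free groups hold internally. Thus every $h\in\FF\setminus\{1\}$ is a positive power of a unique element $u$ that is not a proper power, the {\it root} of $h$. The centralizer $C(h)$ is $u^M$. Two elements commute if the overlap of their axes is at least as long as the sum of their translation lengths.

We also fix a second $\aleph_1$-saturated model, with integers $M'$ and free group $\FF'$. A {\it specialization} is an additive map $\sigma$ from $M$ to $M$ or to $M'$ with $\sigma(1)=1$. The freedom in choosing the two models is needed only for the algorithm.

\subsection{Convex subgroups}
We identify $\FF$ with the vertex set of its Cayley tree. A subset is {\it convex} if it contains the segment $[x,y]$ between any two of its points. Let $Q$ be a convex subgroup. A segment $[x,y]$ is {\it $Q$-short} if $xQ=yQ$, and {\it $Q$-long} otherwise. The following observations will be used without comment.
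\begin{itemize}
\item A segment is covered by every internal path with the same endpoints.
\item If a $Q$-long segment is covered by finitely many segments, then its intersection with one of them is $Q$-long.
\item A subgroup generated by convex sets containing $1$ is convex. Each of its segments is covered by finitely many translates of segments of these sets.
\end{itemize}

\begin{lemma}\label{convex}
Let $L$ be a nontrivial subgroup of $\FF$.
\begin{enumerate}[\rm(a)]
\item Suppose that $a,b\in L$ do not commute. Let $c$ be a point of the axis of $a$ nearest to the axis of $b$. Then every nonempty $L$-invariant convex set contains $c$.
\item If $L$ and $gLg^{-1}$ lie in a convex subgroup $Q$, then $g\in Q\,C(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An invariant convex set meets both axes. If the axes are disjoint, it contains the bridge between them. Otherwise it contains a point $x$ of their overlap, together with $[a^{-2}x,a^2x]$ and $[b^{-2}x,b^2x]$. One of these segments contains the overlap. This proves (a).

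The sets $Q$ and $g^{-1}Q$ are $L$-invariant. If $L$ is nonabelian, they meet by (a). If $L$ is abelian and $1\ne h\in L$, each contains a fundamental segment of the axis of $h$. Hence $h^tg^{-1}Q$ meets $Q$ for some $t\in M$.
\end{proof}

A {\it language} is an internal set $\mathcal L$ of reduced words which contains the letters and is closed under inverses and subwords. Let $d_{\mathcal L}(x,y)$ be the least number of words of $\mathcal L$ into which the reduced word $x^{-1}y$ can be cut. This is an invariant $M$-valued metric, and
\begin{equation}\label{additive}
d_{\mathcal L}(x,z)\geqslant d_{\mathcal L}(x,y)+d_{\mathcal L}(y,z)-1\qquad\text{for }y\in[x,z].
\end{equation}

\subsection{Flows}
A {\it flow} is a sequence $z_t=\pi(\theta^t(w))$, $t\in M$. Here $w$ is an element and $\theta$ an automorphism of a free group of finite rank, and $\pi$ is an internal homomorphism from the internal version of that group to $\FF$. The {\it increments} of $z$ are the elements $z_t^{-1}z_{t+1}$.

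Flows are closed under pointwise products and inverses, under substitutions $t\mapsto at+b$ with $a\in\Z$ and $b\in M$, and under interleaving finitely many flows along residue classes. For products and interleaving one uses free products of the underlying groups. An internal sequence whose increments form a flow is a flow: add a letter $c$ with $\theta(c)=cw$.

\begin{lemma}\label{persist}
{\rm(a)} Every set of equations in finitely many unknowns, without coefficients, is equivalent over $\FF$ to a finite subset. For each $r\in\N$, only countably many subgroups are kernels of homomorphisms $F_r\to\FF$.

{\rm(b)} Two flows that agree on a galaxy agree everywhere.
\end{lemma}

\begin{proof}
(a) As in \cite{Guba}, embed $\FF$ in $SL_2(M)$ and use that the coordinate ring of $SL_2^r$ over $\Z$ is countable and Noetherian.

(b) Suppose that $\pi\theta^t(w)=1$ on a galaxy. Let $R$ be a finite set equivalent to $\{\theta^i(w)\mid i\in\Z\}$. The set of $t$ such that $\pi\theta^t$ kills $R$ is internal, nonempty, and closed under $t\mapsto t\pm1$. Hence it is $M$.
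\end{proof}

A {\it system} is a triple $(V,\psi,\rho)$, where $V\leqslant F$ is finitely generated, $\psi\in\Aut(F)$ satisfies $\psi(V)=V$, and $\rho$ is an internal automorphism of $\FF$. We write $f_t=\rho\psi^t$. An element $\gamma=w\psi^d$ of $V\rtimes_\psi\Z$ is a {\it lift of degree $d$}. It also acts on $F$ as an automorphism. If lifts $\alpha,\beta$ have equal degree, then $\alpha^t\beta^{-t}$ lies in the internal version of $V$, and $\rho(\alpha^t\beta^{-t})$ is a flow with increments $\rho\beta^t(\alpha\beta^{-1})$.

Let $\omega(g)$ be the largest $m$ such that the reduced word $g$ contains the $m$-th power of a nonempty word. A flow is {\it slow} if $\omega(z_t)\leqslant C|t|+b$ for some $C\in\N$ and $b\in M$. Since $\omega(gh)\leqslant\omega(g)+\omega(h)+1$, products of slow flows are slow. If $u$ is not a proper power, then $u^t$ is slow. The next lemma uses an observation of Alibegovi\'c \cite{Al}.

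\begin{lemma}\label{slow}
The flows $\rho(\alpha^t\beta^{-t})$ are slow.
\end{lemma}

\begin{proof}
Let $\theta$ be an automorphism with bounded cancellation constant $B$. If $g$ contains $u^m$, then $\theta(g)$ contains $\theta(u^m)$ with at most $B$ letters removed at each end. Hence $\omega(\theta(g))\geqslant\omega(g)-2B$. Applying this also to $\theta^{-1}$, we see that $\theta$ changes $\omega$ by at most a constant. This constant is finite for $\alpha$, and lies in $M$ for $\rho$. Finally, $\alpha^{t+1}\beta^{-t-1}$ is obtained from $\alpha^t\beta^{-t}$ by applying $\alpha$ and multiplying by $\alpha\beta^{-1}$.
\end{proof}

\subsection{Recurrence}
A set is {\it Borel} if it belongs to the $\sigma$-algebra generated by internal sets. Each interval of infinite length in $M$ carries a complete probability measure, the Loeb measure \cite{Loeb}, which extends the standard part of the normalized counting measure. A subset of $M$ is {\it large} if it meets some such interval in a set of positive measure.

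\begin{lemma}\label{recurrence}
Let a large set $X$ be covered by countably many projections of Borel sets. Then one of them contains two points $t,t+p\in X$ with $0<p\in\Z$.
\end{lemma}

\begin{proof}
Borel sets are obtained from internal sets by the Suslin operation. By saturation so are their projections, which are therefore measurable. One of them meets $X$ in positive measure. The measure is invariant under finite translations, so the finite translates of this intersection cannot be pairwise disjoint.
\end{proof}

\subsection{Actions on $\R$-trees}
Let $V$ be a nonabelian free group of finite rank. An action of $V$ on an $\R$-tree is {\it very small} if nontrivial arc stabilizers are maximal cyclic and tripod stabilizers are trivial.

\begin{theorem}[see \cite{GL,Le}]\label{GL}
Let $T$ be a nontrivial minimal very small $V$-tree.
\begin{enumerate}[\rm(a)]
\item There are finitely many conjugacy classes of arc stabilizers. If one of them is nontrivial, then $T$ collapses onto a nontrivial simplicial metric $V$-tree.
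\item If arc stabilizers are trivial, then each point stabilizer $V_x$ is malnormal, has smaller rank than $V$, and has finitely many orbits of directions at $x$. There are finitely many orbits of points with $V_x\neq1$.
\end{enumerate}
\end{theorem}

Let $\psi\in\Aut(V)$. After passing to a power, $\psi$ preserves a proper free factor system $\mathcal A$, possibly empty, such that no power of $\psi$ preserves a larger one. The case is {\it sporadic} if $V=A_1*A_2$ and $\mathcal A=\{A_1,A_2\}$, or if $V=A_1*\Z$ and $\mathcal A=\{A_1\}$. Then $\psi$ preserves the corresponding one-edge free splitting. In the other cases we have the following statement. Part (a) comes from train tracks \cite{BH,GJLL,Gup}; the arcs in it are the images of the edges. Part (b) is north--south dynamics, see \cite{LL}, \cite[Theorem C]{Gup} and \cite[Theorem 5.1.1]{FMS}, combined with the description of the closure of relative outer space in \cite{Ho}.

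\begin{theorem}\label{NS}
In the non-sporadic case there are minimal $V$-trees $T_+$ and $T_-$ with trivial arc stabilizers, in which $\mathcal A$ is elliptic, with the following properties. The same properties hold with $\psi^{-1}$ in place of $\psi$ and the two trees interchanged.
\begin{enumerate}[\rm(a)]
\item The action on $T_+$ extends to $V\rtimes_\psi\Z$, where $\psi$ acts as a homothety of ratio greater than $1$. The tree is covered by finitely many $V$-orbits of arcs, called {\rm Markov arcs}. Any two endpoints of Markov arcs are joined by a finite chain of Markov arcs placed end to end. If $E$ is a Markov arc, then $\psi E$ is subdivided into finitely many Markov arcs, and all orbits occur in the resulting subdivision of $\psi^nE$ for large $n$.
\item Let $T$ be a nontrivial minimal $V$-tree with trivial arc stabilizers in which $\mathcal A$ is elliptic. If $T$ is not homothetic to $T_-$, then $T\psi^n$ converges projectively to $T_+$.
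\end{enumerate}
\end{theorem}

By (a), every arc of $T_+$ contains, for large $n$, a translate of each $\psi^{-n}E$. Hence $T_+$ is {\it mixing}: every arc is covered by finitely many translates of any given arc. Arcs are always nondegenerate.

\section{Layers and towers}

\subsection{Layers}
\begin{definition}
A {\it layer} consists of convex subgroups $Q^-<Q^+$ of $\FF$, a convex set $Y\ni1$ and a subgroup $H$, such that $Q^+=\langle Q^-,Y\rangle$, $HY=Y$, and
\begin{equation}\label{L}
\text{if $g\in\FF$ and $gY\cap Y$ contains a $Q^-$-long segment, then $g\in H$.}
\end{equation}
\end{definition}

The translates of $Y$ are {\it pieces}. A set {\it crosses} a piece if they share a $Q^-$-long segment. Let $S$ be the bipartite graph whose vertices are the cosets $gQ^-$ and the pieces $gY$ with $g\in Q^+$. A coset and a piece are adjacent if they meet.

The graph $S$ is a tree. It is connected since $Q^+=\langle Q^-,Y\rangle$. An embedded cycle would give a polygon whose sides lie alternately in cosets and in distinct pieces. A side lying in a piece is $Q^-$-long and is covered by the other sides, contrary to \eqref{L}. The same argument shows that a segment $[x,y]\subset Q^+$ crosses exactly the pieces lying on the geodesic of $S$ from $xQ^-$ to $yQ^-$.

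Consider a bi-infinite geodesic of $S$ with successive coset vertices $x_nQ^-$, $n\in\Z$. Its {\it line} is the set of points that lie on $[x_{-n},x_n]$ for all large $n\in\N$. The line crosses exactly the pieces of the geodesic, and so determines it.

By Bass--Serre theory, $Q^+$ is the fundamental group of a graph of groups with two vertex groups $Q^-$ and $H$. There is one edge for each $H$-orbit of cosets $eQ^-$ with $e\in Y$. Its group is $H_e=H\cap eQ^-e^{-1}$, which is identified with $e^{-1}H_ee\leqslant Q^-$. A subgroup $G=\langle G^-,H_0,\mathcal E\rangle$ is {\it adapted} if
\begin{itemize}
\item $1\in\mathcal E\subset Y$, and $\mathcal E$ represents distinct orbits, including all those with $H_e\ne1$;
\item $G^-\leqslant Q^-$ contains $e^{-1}H_ee$ for all $e\in\mathcal E$;
\item $H_0=H$, or $H$ is abelian and $H_0\leqslant H$ contains all $H_e$.
\end{itemize}
By the normal form theorem, $G$ is the fundamental group of the corresponding graph of subgroups, and its tree $S_G$ embeds in $S$. If a nontrivial subgroup of $G$ fixes a coset vertex of $S$, then it fixes one of $S_G$. To see this, project the vertex to $S_G$. If the projection is a piece, the subgroup fixes an edge at this piece, and by the conditions above it fixes such an edge in $S_G$.

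\subsection{Towers}
\begin{definition}
A {\it tower} is a continuous increasing chain of pairs of subgroups $K_j\leqslant P_j$ of $\FF$, indexed by the ordinals up to some countable ordinal. We require that $K_0=P_0=1$ and that each $P_j$ is convex and $\sigma$-internal. The last pair is denoted by $(K,P)$. The {\it step} $j$, leading from $j$ to $j+1$, comes with a linearly ordered set of layers and a countable set of slow flows, called {\it elementary}. The following conditions must hold.
\begin{enumerate}[(T1)]
\item $P_{j+1}$ is the union of the groups $Q^+_\lambda$ of the step, and $Q^-_\lambda=P_j\cup\bigcup_{\mu<\lambda}Q^+_\mu$.
\item Each layer has a set $\mathcal E_\lambda$ such that $\langle K_j,H_\lambda,\mathcal E_\lambda\rangle$ is adapted. Its edge groups are finitely generated, and all but finitely many are trivial. These adapted subgroups generate $K_{j+1}$. So do $K_j$ and the values of the elementary flows of the step. For $j>0$, the values of these flows at finite times lie in $K_j$.
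\item In a layer of step $j$, no half of a line lies in a $P_{j+1}$-short segment, and no nontrivial element fixes a bi-infinite geodesic of $S$ pointwise.
\item For each specialization $\sigma$ there is a homomorphism $\sigma_*$ from $K$ to $\FF$ or $\FF'$, identical on $F$, and for each elementary flow $e$ there is a flow $e^\sigma$ in the target, such that $\sigma_*(e_t)=e^\sigma_{\sigma(t)}$ for all $t\in M$.
\end{enumerate}
In step $0$ there is one layer, $Y=\mathcal E$ consists of $1$ and the basis of $F$, and $H=1$. The elementary flows are the constant flows given by the basis. Thus $K_1=P_1=F$. Each later step is of one of three kinds.

A {\it cyclic step} has one elementary flow $u^t$, where $u\in K_j$ is not a proper power and $u^M\cap P_j=\langle u\rangle$. It has one layer, with $H=u^M$ and $Y$ the convex hull of $H$.

A {\it line step} has one elementary flow $z$, which is regular and $P_j$-straight in the sense of Section 4. It has one layer, with $H=1$ and $Y$ the convex hull of $z$. The set $\mathcal E$ consists of values of $z$.

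An {\it exponential step} is attached to a system $(V,\psi,\rho)$ with $\rho(V)\leqslant K_j$. Its elementary flows are $\rho(\psi^{dt}\gamma^{-t})$ for all lifts $\gamma$ of degree $d\neq0$. Its layers are indexed by the galaxies of infinite $s\in M$. Here $H_s=f_s(V)$, and $\mathcal E_s$ consists of elements $\rho(\psi^r\gamma^{-r/d})$ with $r\in(s+\Z)\cap dM$. Moreover:
\begin{enumerate}[(E1)]
\item the relations $g\in Y_s$ and $g\in Q_s^\pm$ are Borel in $(g,s)$;
\item $Q_s^+/Q_s^-$ has an invariant $\R$-tree metric with trivial arc stabilizers;
\item if a segment $J$ is $P_j$-long and $P_{j+1}$-short, then $J\cap hJ$ is $P_j$-long for some $h\ne1$.
\end{enumerate}
\end{definition}

Property (E3) also holds for a cyclic step, with $h$ a conjugate of $u$.

For a finite set $\Lambda$ of layers of step $j$, let $K_\Lambda$ be generated by $K_j$ and the $H_\lambda,\mathcal E_\lambda$ with $\lambda\in\Lambda$. It is adapted to the last layer $\lambda$ of $\Lambda$, with $G^-=K_{\Lambda\setminus\{\lambda\}}$.

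A {\it monomial} is a finite product of flows $t\mapsto e_{at+b}^{\pm1}$, where $e$ is elementary, $a\in\Z$ and $b\in M$. It is {\it over $K_i$} if only steps before $i$ are used. Constants from $K$ are monomials. A flow $z$ is {\it good} if, for some $0<p\in\Z$, the flows $t\mapsto z_{pt+r}$ with $0\leqslant r<p$ are monomials. A good flow is slow and takes values in $K$. By (T4),
\begin{equation}\label{good}
\sigma_*(z_t)=z^\sigma_{\sigma(t)}\qquad(t\in M)
\end{equation}
for a flow $z^\sigma$. By Lemma \ref{persist}(b), $z^\sigma$ is the only flow that equals $\sigma_*(z_t)$ at finite times.

A flow is {\it tame} if every extension of the tower has a further extension in which it is good. Countably many tame flows can be made good simultaneously, by taking the union of a sequence of extensions.

\begin{lemma}\label{closed}
{\rm(a)} If $L\ne1$ is finitely generated and $L,gLg^{-1}\leqslant K$, then $g\in K\,C(L)$. In particular, $g\in K$ if $L$ is nonabelian.

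{\rm(b)} The root of a nontrivial element of $K$ lies in $K$.
\end{lemma}

\begin{proof}
Conjugate $L$ by an element of $K$ into a group $K_\Lambda$, with the step and then $|\Lambda|$ as small as possible. In the last layer of $\Lambda$, the group $L$ fixes no coset vertex of $S_{K_\Lambda}$, hence none of $S$. By Lemma \ref{convex}(b), $L$ is not conjugate into $Q^-$. So this layer depends only on the conjugacy class of $L$ in $\FF$. The group $L$ has a unique minimal subtree in $S$, possibly a single piece. All pieces of this subtree have the form $kY$ with $k\in K$.

Treat $gLg^{-1}$ in the same way. By Lemma \ref{convex}(b) we may assume that $g\in Q^+$. Then $g$ maps one minimal subtree to the other, so $gkY=k'Y$ with $k,k'\in K$. Since $H\leqslant K$, we get $g\in K$. For (b), take $L$ cyclic. The root lies in $Q^+$ by convexity and preserves the minimal subtree of $L$, so the same argument applies.
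\end{proof}

\begin{lemma}\label{cyclic}
If $1\neq u\in K$ is not a proper power, then the flow $u^t$ is tame.
\end{lemma}

\begin{proof}
Work in an arbitrary extension of the tower. If $u^M\cap P=\langle u\rangle$, add a cyclic step. Condition \eqref{L} holds because a $P$-long segment of $Y$ contains infinitely many periods of the axis of $u$. The new group is $K*_{\langle u\rangle}u^M$, and we put $\sigma_*(u^t)=\sigma_*(u)^{\sigma(t)}$. The first part of (T3) is automatic for a step with one layer. The second holds since $u^M$ is malnormal.

Otherwise $\bar u^n\in P$ for some infinite $n>0$, where $\bar u$ is the cyclic reduction of $u$. Take the layer with $\bar u^n\in Q^+\setminus Q^-$. Cut $[1,\bar u^n]$ into finitely many segments, each $Q^-$-short or contained in a piece. One of them contains $m$ periods, where $n/m$ is finite. Half of these periods already form a $Q^-$-long segment. So this segment lies in a piece $gY$, and $\bar u^r\in gHg^{-1}$ for $0\leqslant r\leqslant m/2$ by \eqref{L}. Hence $H$ is uncountable, and the step is cyclic, say $H=u_1^M$. Then $u$ is conjugate to $u_1^{\pm1}$. By Lemma \ref{closed} a conjugator can be found in $K$, so $u^t$ is good.
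\end{proof}

\section{Flows with tame increments}

The aim of this section is the following statement.

\begin{proposition}\label{integrate}
A slow flow $z$ with $z_0\in K$ and tame increments is tame.
\end{proposition}

We may assume that the increments are good, and it suffices to find one extension of the tower in which $z$ is good. Call a flow $x$ {\it derived} from $z$ if $x_n=gz_{t+pn}y_n$, where $g\in\FF$, $t\in M$, $0\ne p\in\Z$, and $y$ is a monomial. A derived flow is slow and has good increments. If $x_0^{-1}x$ is good, then so is $z$. Indeed, choosing $n$ with $t+pn$ finite shows that $x_0^{-1}g\in K$, and the other residue classes modulo $p$ are reached by multiplying by increments.

Replacing $z$ by a derived flow, we assume that $z_0=1$ and that the increments form a monomial over $K_{j+1}$, with $j$ as small as possible.

\subsection{Shifts}
Choose a countable subgroup $M_0$ of $M$ containing $\Z$ and the offsets $b$ that occur in the increments of $z$ and of the flows of line steps. Take it so large that the following elements are products of values, at times in $M_0$, of elementary flows of earlier steps: the values at finite times of the flows of each step after step $0$, and the elements of $\rho(V)$ for each exponential step. By induction along the tower, $e^\sigma=e$ for every elementary $e$ whenever $\sigma:M\to M$ fixes $M_0$ pointwise.

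A {\it form} is an additive map $\varphi:M\to\mathbb Q$ vanishing on $M_0$. A time $t$ is {\it generic} if $\varphi(t)\ne0$ for some form. Only countably many times are not generic. We may enlarge $M_0$ by countably many elements whenever convenient.

\begin{lemma}\label{shift}
Let $\varphi$ be a form. Take finitely many pairs $(e,s)$ with $e$ elementary and $s\in M$, and let $G_1$ be generated by the values $e_r$, $r\in s+\Z$. For all sufficiently divisible $N\in\N$, the rule $e_r\mapsto e_{r+N\varphi(r)}$ defines an automorphism $\Sigma$ of $G_1$.
\end{lemma}

\begin{proof}
Write $e_t=\pi\theta^t(w)$. Each $e_{s+n}$ is a word, depending only on $n$, in the images of a basis under $\pi\theta^s$. By Lemma \ref{persist}(a), it suffices to check that shifting by $\pm N$ preserves finitely many relations. If $N=m!$ with $m$ infinite, then $\sigma=\mathrm{id}\pm N\varphi$ is a specialization fixing $M_0$, so the relations are preserved by (T4). By overspill they are preserved for some finite $m$, which we can take so large that all $N\varphi(s)$ are integers. The two shifts are mutually inverse, and multiples of $N$ give their powers.
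\end{proof}

We shall freely enlarge $G_1$ and replace $\Sigma$ by a power. For $y\in G_1$, the sequence $\Sigma^n(y)$ extends to a monomial $y[n]$, $n\in M$. If $y\in K_i$, we may arrange that this monomial is over $K_i$.

Let $\lambda$ be the last layer of $\Lambda$. Every finite subset of $K_\Lambda$ lies in an adapted subgroup $G\leqslant K_\Lambda$ with $G^-\leqslant K_{\Lambda\setminus\{\lambda\}}$, such that $\Sigma$ preserves $G^-$, $H_0$ and the double cosets $H_0eG^-$, $e\in\mathcal E$. Indeed, take $G^-$ and $H_0$ generated by finitely many galaxies of values. In an exponential step, $\Sigma(e)\in He$. In a line step, $\Sigma(e)\in eG^-$ as soon as $G^-$ contains the increments in the galaxy of $e$. Thus $G\rtimes\langle\Sigma\rangle$ acts on $S_G$.

\subsection{Reduction to regular flows}
Fix a form $\varphi$ and a time $t$ with $\varphi(t)\neq0$, and put $p=N\varphi(t)$. For $k\in K_{j+1}$, the derived flow
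\begin{equation}\label{x}
x_n=z_{t+pn}\,k[n]\quad\text{has increments }v[n],\quad\text{where } v=k^{-1}z_t^{-1}z_{t+p}\Sigma(k).
\end{equation}
Choose $N$ and $k$ so that $v\in K_\Lambda$ for a set $\Lambda$ of layers of step $j$ of least size. If $v=1$, we are done. Otherwise $\Lambda\ne\varnothing$ by the choice of $j$. Take $G\ni v$ as above. By minimality, $v\Sigma$ fixes no coset vertex of $S_G$.

\medskip
{\it Case 1: $v\Sigma$ fixes a piece.} Changing $k$, we may assume that $v\in H_0$. Suppose that the step is exponential, $v=f_s(h)$, and $q=N\varphi(s)\neq0$. Write $s=r+qm$ with $r\in\Z$, and let $\gamma=\psi^r(h\psi^q)\psi^{-r}$. Then
$$
x_0^{-1}x_n=f_s\bigl((h\psi^q)^n\psi^{-qn}\bigr)=\rho(\psi^{qm}\gamma^{-m})\,\rho(\psi^{q(n+m)}\gamma^{-n-m})^{-1}.
$$
This is a monomial, and we are done.

In all other situations $v[n]=u^{m+qn}$, where $u\in K$ is not a proper power, $m\in M$ and $q\in\Z$. Then $x_0^{-1}x_n=u^{mn+qn(n-1)/2}$. Since $x$ is slow, $q=0$ and $m$ is finite. We are done by Lemma \ref{cyclic}.

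\medskip
{\it Case 2: $v\Sigma$ is hyperbolic, and some $u\ne1$ preserves the line $A$ of its axis.} The root of $u$ also preserves $A$, so we may assume that $u$ is not a proper power. It permutes the pieces of the axis, so after enlarging $H_0$ we have $u\in G$. By (T3), an element preserving $A$ is determined by its translation along the axis in $S$. Hence $v\Sigma(u)v^{-1}=u$. By Lemma \ref{persist}(b), the flow $x_nu[n]x_n^{-1}$ is constant.

Let $n_0=-\lfloor t/p\rfloor$ and $u_0=u[n_0]$. Since $\varphi(n_0)=-1/N$, the form $\varphi$ vanishes on all times occurring in $u_0$. Thus $\Sigma(u_0)=u_0$. By Lemma \ref{closed}, applied to the tower truncated at $j+1$, we have $u=cu_0c^{-1}$ with $c\in K_{j+1}$. Now $c^{-1}v\Sigma(c)$ commutes with $u_0$, so it equals $u_0^m$ for some $m\in M$. Then $u^m\in P_{j+1}$, and (T3) forces $m$ to be finite. The derived flow $x_nc[n]$ has constant increments $u_0^m$. We are again done by Lemma \ref{cyclic}.

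\medskip
We call $z$ {\it regular} if, for every $\varphi$ and $t$ as above, the construction gives a hyperbolic $v\Sigma$ whose line $A$ has trivial stabilizer in $\FF$. We then put $A_t=x_0A$. It remains to prove the proposition for regular flows.

\begin{lemma}\label{local}
Let $z$ be regular and $t$ generic. There is an infinite $\nu>0$ such that, for each convex subgroup $Q\geqslant P_{j+1}$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item no half of $A_t$ lies in a $Q$-short segment;
\item $z_{t+r}\notin z_tQ$ for all infinite $r$ with $|r|\leqslant\nu$.
\end{enumerate}
If they hold, then $[z_{t-r'},z_{t+r}]\cap z_tQ=A_t$ for all infinite $r,r'\in[0,\nu]$.
\end{lemma}

\begin{proof}
For $n\in\Z$, the coset $x_0^{-1}x_nQ^-$ is the image of the base vertex under $(v\Sigma)^n$. After passing to a power of $v\Sigma$, the segments $[x_{n-1},x_n]$ and $[x_{n+1},x_{n+2}]$ are therefore disjoint for all $n\in\Z$. By overspill this holds up to some infinite value of $|n|$. In this range the medians $m_n$ of $x_{n-1},x_n,x_{n+1}$ lie in order on a segment. Moreover, $A_t=\bigcup_{n\in\Z}[m_n,m_{n+1}]$ and $m_n\in z_{t+pn}P_{j+1}$. For infinite $n$, the segment $[m_0,m_n]$ contains a half of $A_t$. Conversely, a segment containing a half of $A_t$ contains some $m_n$ with $n$ infinite, by overspill. All statements follow.
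\end{proof}

We call $z$ {\it $Q$-straight} if (i) and (ii) hold for every generic $t$. By (T3), $z$ is $P_{j+1}$-straight. In particular, $A_t$ does not depend on the choices made.

\subsection{Overlaps of regular flows}
\begin{lemma}\label{rigid}
Let $z,z'$ be regular, and suppose that $A_t=gA'_s$ for generic $t,s$ and some $g\in\FF$. Let $\varphi$ be a form with $\varphi(t),\varphi(s)\ne0$. Then there are nonzero integers $p,q$ with $p/q=\varphi(t)/\varphi(s)$ and a monomial $y$ over $K_{j+1}$ such that
$$
z_{t+pn}=g\,z'_{s+qn}\,y_n\qquad\text{for all }n\in M.
$$
\end{lemma}

\begin{proof}
Use \eqref{x} for both flows, with a common $N$. The element $c=x_0^{-1}gx'_0$ maps $A'$ to $A$. All segments of a line are $Q^+$-short and some are $Q^-$-long, so both lines belong to the same layer. Thus $c$ maps the pieces of one axis to those of the other, and we may assume that $v,v',c$ lie in one group $G$. The hyperbolic elements $v\Sigma$ and $cv'\Sigma c^{-1}$ have the same axis. Their quotient lies in $G$ and preserves $A$, so it is trivial. Hence $\Sigma(c)=v^{-1}cv'$. This gives $x_n^{-1}gx'_n=c[n]$ for all $n\in\Z$, and so for all $n\in M$.
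\end{proof}

For the next two lemmas, let $Q=P_i$ with $i>j$, and let $z$ be regular and $Q$-straight. A {\it return} is an interval $[s,t]$ of infinite length with $z_sQ=z_tQ$.

\begin{lemma}\label{cross}
{\rm(a)} Every return contains a time that is not generic.

{\rm(b)} Every $Q$-long segment $J\subset[z_a,z_b]$ has a $Q$-long subsegment $J_1$ with the following property. Each coset of $Q$ that meets $J_1$ meets $J$ in a line $A_t$, where $t$ is generic and lies between $a$ and $b$.
\end{lemma}

\begin{proof}
(a) Suppose that all times of a return $[s,t]$ are generic. Take a language $\mathcal L\subset Q$ containing all increments and $z_s^{-1}z_t$, and write $d=d_{\mathcal L}$. Choose $r\in[s,t]$ maximizing $d(z_s,z_r)$. By straightness the maximum is infinite, so $r-s$ and $t-r$ are infinite. Take a small infinite $n>0$ and a point $y\in A_r\subset[z_{r-n},z_{r+n}]$. It lies on some $[z_{r'},z_{r'+1}]$ with $|r'-r|\leqslant n$, and $r'-r$ is finite by straightness. Thus $d(y,z_r)$ is finite, whereas both distances $d(y,z_{r\pm n})$ are infinite. The point $y$ lies on $[z_s,z_{r+n}]$ or on $[z_s,z_{r-n}]$. By \eqref{additive}, this contradicts the choice of $r$.

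(b) If an interval $[a',b']$ contains no return and $t\in[a',b']$ is generic and infinitely far from its ends, then
\begin{equation}\label{through}
[z_{a'},z_{b'}]\cap z_tQ=A_t.
\end{equation}
This follows from Lemma \ref{local}, since $[z_{a'},z_{t-r}]$ and $[z_{t+r},z_{b'}]$ miss $z_tQ$ for small infinite $r>0$.

The points $z_t$ with $t$ not generic project to countably many points of $J$. Since $Q$ is $\sigma$-internal, saturation gives a $Q$-long subsegment $J'$ that misses the $Q$-cosets of these projections. Take a minimal interval $[a',b']$ of times between $a$ and $b$ such that $J'\subset[z_{a'},z_{b'}]$. For its interior times $t$, the point $z_t$ projects into $J'$. So all its times are generic, and by (a) it contains no return. Now \eqref{through} applies to every coset meeting $J'$, except the two at its ends.
\end{proof}

\begin{lemma}\label{self}
{\rm(a)} If $z$ has a return, then it satisfies an identity $z_{a+pn}=z_{b-pn}y_n$, where $p\neq0$ and $y$ is a monomial. Moreover, $s+t\in a+b+\Z$ for every return $[s,t]$.

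{\rm(b)} Let $Y$ be the convex hull of $z$. If $gY\cap Y$ contains a $Q$-long segment, then $g=1$.
\end{lemma}

\begin{proof}
Regard $M/\Z$ as a vector space over $\mathbb Q$. A {\it symmetry} is a pair $(g,\alpha)$, where $g\in\FF$ and $\alpha$ is an affine map of $M/\Z$ with nonzero rational slope, such that $gz_\tau Q=z_{\alpha(\tau)}Q$ for all galaxies $\tau$. Symmetries form a group, and Lemma \ref{rigid} with $z'=z$ produces symmetries.

\medskip
{\bf Claim.} If $(1,\alpha)$ is a symmetry with positive slope, then $\alpha=\mathrm{id}$.

Suppose not, and lift $\alpha$ to an internal map of $M$. After inverting $\alpha$ if necessary, $\alpha(t)-t$ is positive and infinite for all $t\geqslant t_1$. The intervals $[\alpha^{2m}(t_1),\alpha^{2m+1}(t_1)]$ with $0\leqslant m\in M$ are uncountably many disjoint returns. This contradicts Lemma \ref{cross}(a) and proves the claim.

\medskip
(a) Let $[s,t]$ be a return, and choose $r\in[s,t]$ with $z_r\notin z_sQ$. Apply Lemma \ref{cross}(b) twice to the $Q$-long segment $[z_s,z_r]\cap[z_r,z_t]$. We get generic times $a\in[s,r]$ and $b\in[r,t]$, in distinct galaxies, with $A_a=A_b$. Lemma \ref{rigid} gives an identity and a symmetry $(1,\alpha)$ with $\alpha(b)=a$. By the claim, $\alpha$ has negative slope, $\alpha^2=\mathrm{id}$, and $\alpha$ is the same for all returns. Thus $\alpha(\tau)=a+b-\tau$, and the fixed galaxy of $\alpha$ lies strictly inside every return. The galaxies $\alpha(s)$ and $t$ lie on the same side of it and give the same coset of $Q$. Hence they coincide.

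(b) Suppose that $g\neq1$. Lemmas \ref{cross}(b) and \ref{rigid} give a symmetry with first entry $g$. Its square $(h,\alpha)$ has $h\ne1$ and positive slope. By (a), there are no returns after some time $t_0$. Hence $z_t$ converges internally to an end $\xi$ of the tree as $t\to+\infty$. If $h\xi\ne\xi$, the $Q$-short segments $[hz_t,z_{\alpha(t)}]$ would contain a common point for all large $t$, and there would be returns after $t_0$. So $h\xi=\xi$. Replacing $h$ by $h^{-1}$ if necessary, we may assume that $h$ translates a subray $R$ of $[z_{t_0},\xi)$ into itself.

The ray $R$ is covered by the cosets $z_sQ$. By \eqref{through}, $R\cap z_sQ=A_s$ for all large generic $s$. Fix one such time $t$. The lines $h^mA_t$ with $0\leqslant m\in M$ are intersections of $R$ with cosets of $Q$, and they are distinct by regularity. There are uncountably many of them. So $h^mA_t=A_s$ for some $m$ and some $s$ that is rationally independent of $t$ modulo $M_0$. The ratio $\varphi(s)/\varphi(t)$ can now be prescribed. Lemma \ref{rigid} gives two symmetries with first entry $h^m$ and different positive slopes, contrary to the claim.
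\end{proof}

\subsection{Proof of Proposition \ref{integrate}}
Let $z$ be regular. It is $P_{j+1}$-straight, and condition (i) of Lemma \ref{local} passes to limit ordinals.

Suppose first that $z$ is $P_i$-straight but not $P_{i+1}$-straight for some $i>j$. Then some segment $J=[z_t,z_{t+r}]$ is $P_i$-long and $P_{i+1}$-short. By (E3) and Lemma \ref{self}(b), step $i$ is neither cyclic nor exponential. So it is a line step, with flow $z'$, and a $P_i$-long subsegment of $J$ lies in a translate $g[z'_a,z'_b]$. Applying Lemma \ref{cross}(b) to $z$ and then to $z'$, we find generic $t',s$ with $A_{t'}=gA'_s$. By Lemma \ref{rigid}, the monomial $z'_{s+qn}$ is derived from $z$. Hence $z$ is good.

Suppose now that $z$ is $P$-straight. We add a line step with flow $z$. Condition \eqref{L} is Lemma \ref{self}(b), and (T3) is clear. Let $\mathcal E\ni z_0$ contain one value of $z$ from each coset $z_tP$. By Lemma \ref{self}(a), all values of $z$ lie in $\langle K,\mathcal E\rangle$. This group is the free product of $K$ and the free group on $\mathcal E\setminus\{1\}$.

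It remains to check (T4). Let $w$ be the flow of increments of $z$, and let $z^\sigma$ be the flow with increments $w^\sigma$ and $z_0^\sigma=1$. Put $\sigma_*(z_t)=z^\sigma_{\sigma(t)}$ at the times chosen for $\mathcal E$. By \eqref{good} for $w$, this formula holds on their galaxies. If there are no returns, we are done.

Otherwise, consider the identity $z_{b-pn}^{-1}z_{a+pn}=y_n$ from Lemma \ref{self}(a). On the galaxy of those $n$ for which $a-b+2pn$ is finite, its left side is a finite product of increments. Applying $\sigma_*$ there and using Lemma \ref{persist}(b), we obtain $z^\sigma_{\sigma(a)+pn}=z^\sigma_{\sigma(b)-pn}y_n^\sigma$ for all $n$. This extends the formula to the remaining galaxies. \hfill$\Box$

\section{Bounded systems}

From now on, all systems satisfy $\rho(V)\leqslant K$. A system is {\it tame} if the flows $f_t(v)$ are tame for all $v\in V$. This is automatic if $V$ is cyclic, since then $\psi^2$ fixes $V$ pointwise.

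\begin{lemma}\label{lifts}
\begin{enumerate}[\rm(a)]
\item If $(V,\psi,\rho)$ is tame, then the flows $\rho(\alpha^t\beta^{-t})$ and $\rho\alpha^t(v)$ are tame for all lifts $\alpha,\beta$ of equal degree and all $v\in V$.
\item If $(V,\delta,\rho\psi^r)$ is tame for some lift $\delta$ of nonzero degree and some $r\in\Z$, then $(V,\psi,\rho)$ is tame.
\item Let $V\rtimes_\psi\Z$ act on a simplicial tree, inducing the identity on the quotient by $V$. Suppose that each vertex $x$ is fixed by a lift $\delta$ of degree $1$ such that $\rho\delta^t(v)$ is tame for all $v\in V_x$. Then $(V,\psi,\rho)$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\alpha$ has degree $d$, then $\rho(\alpha^t\psi^{-dt})$ is tame by Lemma \ref{slow} and Proposition \ref{integrate}. The flows in question are products of such flows, their inverses, and flows $f_{dt}(v)$.

(b) Let $d$ be the degree of $\delta$. By (a), all flows $f_{r+dt}(v)$ are tame. It remains to note that $f_{r+i+dt}(v)=f_{r+dt}(\psi^i(v))$.

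(c) Write $\alpha\sim\beta$ if $\rho(\alpha^t\beta^{-t})$ is tame. This is an equivalence relation on the lifts of degree 1. By Proposition \ref{integrate}, all such lifts that fix a given vertex are equivalent. Every edge is fixed by such a lift, so all elliptic lifts of degree 1 are equivalent. In particular, $\delta\sim v\delta v^{-1}$ for elliptic $\delta$ and all $v\in V$. This means that $\rho\delta^t(v)$ is tame, and (b) applies.
\end{proof}

A system is {\it bounded} if $f_t(V)$ is conjugate into $P$ for a large set of times $t$.

\begin{proposition}\label{bounded}
Every bounded system is tame.
\end{proposition}

\begin{proof}
We may assume that $V$ is nonabelian. Let $X_i$ be the $\sigma$-internal set of $t$ for which $f_t(V)$ is conjugate into $P_i$. It is a union of galaxies. By countable additivity, the least $i$ such that $X_i$ is large is a successor $j+1$. We use lexicographic induction on the pair $(j,\operatorname{rank}V)$.

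Fix an interval in which $X_{j+1}$ has positive measure. For finitely generated $W\leqslant V$ and integers $r$ and $d>0$, consider the set of $t\in r+dM$ such that $f_t(W)$ is conjugate into $P_j$. Remove from $X_{j+1}$ all those sets of this form that are null in the interval. They include $X_j$. The remaining set $X$ is large.

\medskip
{\it Step 1: an invariant tree.} A {\it description} at time $t$ consists of an element $c\in\FF$, a layer of step $j$, and an adapted subgroup $G\geqslant c^{-1}f_t(V)c$, such that $c^{-1}f_t(V)c$ fixes no coset vertex of $S_G$. We record it by four finite lists: generators of $G^-$, generators of $H_0$, the set $\mathcal E$, and the elements $c^{-1}f_t(a)c$ for $a$ in a fixed basis of $V$. If the step is exponential, with system $(V',\theta,\rho')$, we also record a time $s$ of the layer. In that case we take $H_0=H$ and use the image of a fixed basis of $V'$ under $\rho'\theta^s$ as the second list.

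Every $t\in X$ has a description. Take $c$ from Lemma \ref{convex}(a) for $f_t(V)$, and the first layer whose group $Q^+$ contains $c^{-1}f_t(V)c$. Then $f_t(V)$ is not conjugate into $Q^-$.

The {\it type} of a description consists of the lengths of its lists and the set of relations among their entries. By Lemma \ref{persist}(a), there are countably many types. By (E1), being a description of a given type is a Borel condition. By Lemma \ref{recurrence}, there are $t,t+p\in X$ with descriptions of the same type. We mark the data of the second one by primes. There is an isomorphism $\iota:G\to G'$ respecting the lists, and it induces an isomorphism $S_G\to S_{G'}$.

Both descriptions concern the group $L=f_t(V)=f_{t+p}(V)$. By Lemma \ref{convex}(b), their layers coincide and $cQ^+=c'Q^+$. Let $S_L$ be the unique minimal $L$-subtree of $cS=c'S$, possibly a single piece. The map $c'\iota c^{-1}$ restricts to an automorphism of $S_L$ which conjugates the action of $f_t(v)$ to that of $f_t(\psi^p(v))$. Thus the action of $V$ on $S_L$ through $f_t$ extends to all lifts of degree divisible by $p$.

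The quotient $S_L/V$ is finite. Choose a multiple $d>0$ of $p$ such that $\psi^d$ acts trivially on it, and write $t=r+dm$ with $r\in\Z$. By Lemma \ref{lifts}(b) and (c), it suffices to prove the following. If a lift $\delta$ of degree $d$ fixes a vertex with stabilizer $W\leqslant V$, then the flows $n\mapsto\rho\psi^r\delta^n(w)$ are tame for all $w\in W$. We may assume that $W$ is nonabelian.

\medskip
{\it Step 2: coset vertices.} The group $\rho\psi^r\delta^n(W)$ is conjugate to $f_{r+dn}(W)$. If the step is exponential, then $W$ has smaller rank than $V$ by (E2) and Theorem \ref{GL}(b). So induction applies to $(W,\delta,\rho\psi^r)$.

In the other steps the edge groups are cyclic or trivial, so $W$ is finitely generated. Moreover, $f_t(W)$ is conjugate into $Q^-=P_j$. By the choice of $X$, the same holds for a large set of times in $r+dM$. Induction applies again.

\medskip
{\it Step 3: pieces.} Since $W$ is nonabelian, the step is exponential. For a piece $gY$ of $S_L$, define an embedding $\chi_g$ of its $V$-stabilizer into $V'$ by
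$$
f_t(w)=g\,\rho'\theta^s(\chi_g(w))\,g^{-1}.
$$
Changing $g$ within $gH$ changes $\chi_g$ by an inner automorphism. The lift $\psi^p$ takes $gY$ to $g'Y$, where $g'=c'\iota(c^{-1}g)$. Applying $\iota$ shows that $\chi_{g'}\psi^p=\theta^{s'-s}\chi_g$, and $s'-s$ is finite. Consequently, if $\delta$ fixes $gY$, then $\chi_g\delta=\eta\chi_g$ for some $\eta\in V'\rtimes_\theta\Z$. By Lemma \ref{persist}(b),
$$
f_t\delta^n(w)=g\,\rho'\theta^s\eta^n(\chi_g(w))\,g^{-1}\qquad(w\in W,\ n\in M).
$$
The system $(V',\theta,\rho'\theta^s)$ has good flows. By Lemma \ref{lifts}(a), we can extend the tower so that all flows $\rho'\theta^s\eta^n(\chi_g(w))$ are good. The automorphisms $f_t\delta^{-m}$ and $\rho\psi^r$ differ by an inner automorphism. So the flows $\rho\psi^r\delta^n(w)$ are conjugates of good flows by a single element of $\FF$. Taking $n=0$ and using Lemma \ref{closed}(a), we see that this element lies in $K$. Hence these flows are good.
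\end{proof}

\section{Construction of exponential steps}

\begin{proposition}\label{all}
Every system $(V,\psi,\rho)$ with $V$ malnormal in $F$ is tame.
\end{proposition}

The proof occupies this section. We use induction on the rank of $V$ and start with an arbitrary extension of the tower. By Lemma \ref{lifts}(b), we may replace $\psi$ by a power. In the sporadic case, the proposition follows from the induction hypothesis and Lemma \ref{lifts}(c). So we assume that $T_\pm$ and $\mathcal A$ are as in Theorem \ref{NS}. Statements made for $T_+$ and positive times have symmetric versions for $T_-$ and negative times.

By Theorem \ref{GL}(b), the induction hypothesis applies to point stabilizers. Using Lemmas \ref{lifts}(a) and \ref{cyclic}, we extend the tower so that the following countably many flows are good:
\begin{equation}\label{prepared}
\rho(v)^t\quad(v\in V),\qquad\rho(\alpha^t\beta^{-t}).
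\end{equation}
Here $\alpha,\beta$ range over the pairs of lifts of equal nonzero degree with a common fixed point in $T_+$ or in $T_-$. If the system is now bounded, we are done by Proposition \ref{bounded}. We assume that it is not bounded, and show that it defines an exponential step.

\subsection{Tiles}
For a lift $\gamma$ of degree $d\ne0$ and $t\in dM$, put $p_t(\gamma)=\rho(\psi^t\gamma^{-t/d})$.

A {\it germ} is the direction determined by a Markov arc at one of its endpoints. The group $V$ acts freely on germs with finitely many orbits, and $\psi$ permutes these orbits. After passing to a power, we may assume that $\psi$ preserves each orbit. Choose orbit representatives $\kappa$, and let $\gamma_\kappa$ be the lift of degree 1 that fixes $\kappa$. For $a\in V$, put $x_t(a\kappa)=f_t(a)p_t(\gamma_\kappa)$. Since $\psi a\kappa=(\psi a\gamma_\kappa^{-1})\kappa$, we have
\begin{equation}\label{recursion}
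x_{t+1}(\xi)=x_t(\psi\xi)\qquad\text{for every germ }\xi.
\end{equation}
If $\xi,\xi'$ are germs at the same point, then $x_t(\xi)^{-1}x_t(\xi')\in K$ by \eqref{prepared}.

If $\xi,\xi'$ are the two germs of a Markov arc $E$, put $E(t)=[x_t(\xi),x_t(\xi')]$. Its translates are {\it tiles of level $t$}. If $\xi,\xi'$ are the two germs at an interior subdivision point of some $\psi E$, the translates of $[x_t(\xi),x_t(\xi')]$ are {\it joints of level $t$}. There are finitely many $V$-orbits of such pairs of germs.

Choose a language $\mathcal L_0\subset P$ containing the labels of all joints, for both trees, and the image of a basis of $V$ under $\rho$. We also put into $\mathcal L_0$ all values of $\rho\gamma^t(a)$, where $a$ runs through bases of the groups of $\mathcal A$, and $\gamma$ is a fixed lift of nonzero degree normalizing the group in question. These flows are good by \eqref{prepared}. For $0\leqslant\nu\in M$, let $\mathcal L_\nu$ be obtained by adding the subwords of all powers of $\rho(v)$, for all $v$ of length at most $\nu$ in the internal version of $V$. If $\nu$ is finite, then $\mathcal L_\nu\subset P$.

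\subsection{Growth}
Fix $\nu$ for the moment, and measure all lengths by $d=d_{\mathcal L_\nu}$. Let $\ell(t)$ be the maximal length of a cyclic reduction of $f_t(v)$, where $v$ has length at most 2 in the basis of $V$. For a $V$-tree $T$, define $\ell(T)$ in the same way by translation lengths. Clearly $\ell(t)$ is finite for finite $t$. The constants in the symbols $O$ and $\asymp$ are finite.

Let $c_t$ be the point from Lemma \ref{convex}(a) for the images of the first two basis elements under $f_t$. The bridges and overlaps between the axes of the images of the basis have length $O(\ell(t))$. So these images move $c_t$ by $O(\ell(t))$, and $\ell(t+1)\asymp\ell(t)$. By Lemma \ref{convex}(a), $c_{t+1}$ lies in the convex hull of $f_t(V)c_t$, whence $d(c_t,c_{t+1})=O(\ell(t))$. These constants are uniform in $t$, since an internal function with values in $\N$ is bounded.

Suppose that $\ell(t)$ is infinite. Take the points at distance $O(\ell(t))$ from $c_t$, with the standard part of $d/\ell(t)$ as distance. By \eqref{additive} and saturation, the associated metric space is a complete $\R$-tree, the {\it cone} at time $t$. The group $V$ acts on it through $f_t$. Let $T_t$ be the minimal subtree. For $n\in\Z$, the number $\ell(T_t\psi^n)$ is the standard part of $\ell(t+n)/\ell(t)$. By the choice of $\mathcal L_0$, the system $\mathcal A$ is elliptic in $T_t$.

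If $1\ne h\in\FF$ fixes an arc of the cone, then this arc is represented by a segment of the axis of $h$ that contains infinitely many periods. Hence the root of $h$ also fixes the arc, $h$ fixes no tripod, and two elements fixing a common arc commute. So $T_t$ is very small.

\begin{lemma}\label{growth}
There are finite $\nu,C>0$ such that, for every infinite $t>0$, the tree $T_t$ is homothetic to $T_+$ and
\begin{equation}\label{decay}
\ell(t-n)\leqslant C2^{-n/\nu}\ell(t)\qquad(0\leqslant n\leqslant t).
\end{equation}
The same $\nu$ works for negative times.
\end{lemma}

\begin{proof}
Consider the following internal property of $\nu$.
\begin{equation}\label{flare}
\text{If $\ell(t)\geqslant\nu$, then $\ell(t')\geqslant2\ell(t)$ for some $t'$ with $|t'-t|\leqslant\nu$.}
\end{equation}
We first prove it for infinite $\nu$. If it fails at $t_0$, then $\ell(T_{t_0}\psi^n)$ is bounded for $n\in\Z$. By Theorem \ref{NS}(b), $T_{t_0}$ has a nontrivial arc stabilizer. By Theorem \ref{GL}(a) and Serre's lemma, $\ell(T_{t_0}\psi^n)$ is then also bounded away from $0$. By overspill, $\ell(t)\asymp\ell(t_0)$ on an interval of infinite length. So $T_t$ has a nontrivial arc stabilizer for a large set of $t$.

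The finite set of conjugacy classes of arc stabilizers of $T_t$ is a Borel function of $t$ with countably many values. By Lemma \ref{recurrence}, it takes the same value at some $t$ and $t+p$. Hence an arc of $T_t$ is fixed by an element $v\ne1$ whose conjugacy class is $\psi$-periodic. Then $f_t(v)$ is conjugate to $\rho(v')$ for some $v'\in V$. Since $\nu$ is infinite, its axis has diameter 1 and cannot represent an arc. This is a contradiction.

By overspill, \eqref{flare} holds for some finite $\nu$, which we fix. Since $\mathcal L_\nu\subset P$ and the system is not bounded, overspill shows that $\ell$ is unbounded on $\N$. Let $m(t)$ be the maximum of $\ell$ on $[-2\nu,t]$. For all $t$ beyond some finite time, \eqref{flare} shows that this maximum is attained within $\nu$ of $t$, and that $m(t+\nu)\geqslant2m(t)$. This gives \eqref{decay}.

For infinite $t>0$, it follows that $\ell(T_t\psi^{-n})\to0$. By Theorem \ref{GL}(a), $T_t$ has trivial arc stabilizers. By Theorem \ref{NS}(b) for $\psi^{-1}$, it is homothetic to $T_+$.
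\end{proof}

We keep this $\nu$ from now on. Summing the distances $d(c_r,c_{r+1})$ and using \eqref{decay}, we get $d(1,c_t)=O(\ell(t))$. Hence $d(1,f_t(v))=O(\ell(t))$ for each $v\in V$. Since $p_{t+d}(\gamma)=f_t(\psi^d\gamma^{-1})p_t(\gamma)$, a second summation gives $d(1,p_t(\gamma))=O(\ell(t))$, uniformly in $t$.

For infinite $t>0$, regard the completion $\overline T_+$ as a subtree of the cone. For $\gamma$ of degree $d>0$ we have
$$
p_t(\gamma)=f_t(\gamma^{-n}\psi^{dn})\,p_{t-dn}(\gamma).
$$
Fix $o\in T_+$. By \eqref{decay}, the distance in the cone at time $t$ from $p_{t-dn}(\gamma)$ to $\psi^{-dn}o$ tends to $0$. So the distance from $p_t(\gamma)$ to $\gamma^{-n}o$ tends to $0$. Therefore {\it $p_t(\gamma)$ represents the unique fixed point of $\gamma$ in $\overline T_+$}. In particular, $x_t(\xi)$ represents the base point of $\xi$.

For infinite $s$, put $H_s=f_s(V)$. Let $Y_s$ be the convex hull of the sets $H_sp_t(\gamma)$ with $t\in s+\Z$. It contains $1=p_s(\psi)$, and its image in the cone lies between $T_\pm$ and $\overline T_\pm$. A segment in a translate of $Y_s$ is {\it essential} if its length is $\asymp\ell(s)$.

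\subsection{Transversality}
We note two consequences of mixing. First, every arc $I\subset T_+$ contains three disjoint translates of some arc. Two of them are coherently oriented, so there is a hyperbolic $b\in V$ such that $bI\cap I$ is an arc. Repeating this in a subarc shorter than the translation length of the root of $b$, we find a second such element that does not commute with $b$.

Second, no $h\in\FF\setminus\{1\}$ fixes an arc $I$ of $T_+$ in the cone. Otherwise $h$ would commute with its conjugates by the images of these two elements, and hence with both images.

\begin{lemma}\label{transverse}
If $g\in\FF$ and $gY_s\cap Y_s$ contains an essential segment, then $g\in H_s$.
\end{lemma}

\begin{proof}
Suppose that $g=f_s(h)$ with $h\notin V$. We first play ping-pong before applying $f_s$. Let $Z\subset F$ be the convex hull of $V$, and let $Z'=hZ$. Every point of $\FF$ has a projection to $Z\cup\partial Z$. Let $\Pi$ be the projection of $Z'$. If $Z\cap Z'=\varnothing$, then $\Pi$ is a vertex or an end. Otherwise $h\in F$, and $\Pi=Z\cap Z'$ is finite by malnormality. Call $a\in V$ {\it exceptional} if $a\Pi$ meets $\Pi$. The exceptional elements form a finite set or a cyclic group. Let $U$ be the set of points whose projection is not in $\Pi$.

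Define $U'$ and the exceptional elements of $hVh^{-1}$ symmetrically. The sets $U$ and $U'$ are disjoint. Non-exceptional elements of $V$ map $U'$ into $U$, and those of $hVh^{-1}$ map $U$ into $U'$. So an alternating product of an odd number of non-exceptional elements is nontrivial. We transport this conclusion to $H_s$ and $gH_sg^{-1}$ by $f_s$.

In the cone, choose an arc $I\subset T_+\cap gT_+$. Shrink it so that no nontrivial exceptional element maps a subarc of $I$ into $I$. This is possible because arc stabilizers are trivial. Fix three disjoint subarcs of $I$. By mixing, each of the two groups has a finite subset by which every direction in $I$ can be moved into each of the three subarcs.

Start with a direction in $I$ and move it $2n$ times, using the two finite sets alternately. At each move, choose between two subarcs that do not contain the current direction. The $4^n$ resulting products are distinct. Indeed, the quotient of two of them is an alternating product, of odd length, of nontrivial elements that map subarcs of $I$ into $I$.

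On the other hand, identify $I$ with an interval in $\R$. Near the initial direction, each product acts as a word of length $2n$ in finitely many isometries of $\R$. These generate a virtually abelian group, so the number of possible actions is polynomial in $n$. Hence a nontrivial element fixes a subarc of $I$, a contradiction.
\end{proof}

\subsection{Cutting segments}
A segment is {\it simple of scale $s$}, where $s$ is infinite, if its length is $\asymp\ell(s)$ and it is covered by two segments in translates of $Y_s$ together with finitely many segments of length at most 1. Such a segment contains an essential segment of a translate of $Y_s$.

\begin{lemma}\label{tiles}
Let $t>0$ be infinite.
\begin{enumerate}[\rm(a)]
\item Every subsegment of infinite length of a tile of level $t$ is simple of positive scale.
\item If $s$ and $t-s$ are positive and infinite, then every essential segment of $Y_t$ contains a translate of each $E(s)$, up to ends of finite length.
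\item For every segment $I\subset Y_t$ there is $C\in\N$ such that each subsegment of $I$ can be cut into at most $C$ parts, each $P$-short or simple of positive scale.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<s\leqslant t$ be infinite. By \eqref{recursion} and internal induction, the endpoints of $E(t)$ are joined by a path that consists alternately of tiles of level $s$ and joints of levels in $[s,t)$. If a joint comes from a pair of germs $(\xi,\xi')$, then the adjacent tiles meet it along germs in the orbits of $\xi$ and $\xi'$. Joints have length at most 1.

We claim that consecutive tiles have no essential overlap. Let the joint between them have level $r$ and come from the pair $(\kappa,a\kappa')$, where $\kappa\ne a\kappa'$. Its label is $w=\rho(\gamma_\kappa^ra\gamma_{\kappa'}^{-r})$. Translate the path so that the first tile lies in $Y_s$ and ends at $p_s(\gamma_\kappa)$. Then the second tile lies in $gY_s$, where $g=p_s(\gamma_\kappa)\,w\,p_s(\gamma_{\kappa'})^{-1}$.

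If the overlap is essential, Lemma \ref{transverse} gives $g=f_s(b)$ with $b\in V$. In the cone, the germs $\kappa$ and $b\kappa'$ then coincide. So $\kappa=\kappa'$ and $b=1$. Hence $w=1$ and $a=1$, a contradiction. This proves the claim.

Thus the path consists of segments of length $\asymp\ell(s)$ with negligible cancellation between neighbours. Since we are in a tree, non-consecutive tiles are disjoint, and $E(t)$ passes through all tiles in order, apart from inessential ends. Refining the path to any infinite level $s'\in(0,s]$ shows that these ends are shorter than $\ell(s')$. So they have finite length.

Let $J\subset E(t)$ have infinite length, and choose $s\leqslant t$ such that this length is $\asymp\ell(s)$. If $t-s$ is finite, then $J\subset Y_s$. Otherwise, for a suitable finite $n$, the segment $J$ meets at most two tiles of level $s+n$ and three joints. This proves (a). An essential segment of $Y_t$ contains, up to inessential ends, a tile of level $t-n$ for some finite $n$. Now (b) follows from Theorem \ref{NS}(a).

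We turn to (c). The property passes to subsegments and to segments covered by finitely many segments that have it. For any two germs, $[x_r(\xi),x_r(\xi')]$ is covered by tiles and $P$-short segments, and their number does not depend on $r$. So it suffices to prove (c) for one segment $[x_t(\xi),p_t(\gamma)]$ for each lift $\gamma$ of degree $d>0$. Here we may move $t$ within its galaxy, since this changes $p_t(\gamma)$ by an element of $H_t$.

Let $y$ be the fixed point of $\gamma$. We may choose $\xi$, with base point $o$, so that $[o,\gamma o]$ misses $y$. This is automatic if $y\notin T_+$. If $y\in T_+$, then some lift $a\gamma^n$ with $a\in V_y$ and $n>0$ fixes a direction at $y$, by Theorem \ref{GL}(b). We replace $\gamma$ by this lift and take $o$ in that direction. By \eqref{prepared}, this moves $p_t(\gamma)$ along a $P$-short segment.

Put $p=p_t(\gamma)$ and $y_r=p\,p_r(\gamma)^{-1}x_r(\xi)$ for $r\in[0,t]\cap dM$. Then $y_t=x_t(\xi)$, and $y_0$ is at finite distance from $p$. The triple $(p,y_r,y_{r+d})$ is a translate of $(p_r(\gamma),x_r(\xi),x_r(\gamma\xi))$. So all points of $[y_r,y_{r+d}]$ are at distance $\asymp\ell(r)$ from $p$, uniformly for infinite $r$.

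Let $J\subset[y_t,p]$, and let $D$ be the greatest distance from $p$ to a point of $J$. If $D$ is finite, then $J$ is $P$-short. Otherwise $D\asymp\ell(s)$ for some infinite $s$. If $J$ has length at least $D/2$, then it lies in $[y_r,p]$ for some $r\in s+\Z$, and so it is simple of scale $s$. If $J$ is shorter, then by \eqref{decay} it meets a bounded number of the segments $[y_r,y_{r+d}]$. These have property (c) with a uniform constant.
\end{proof}

\begin{lemma}\label{long}
An essential segment of $Y_t$ is $P$-long. It does not lie in a translate of $Y_{t'}$ if $t$ and $t'$ have opposite signs.
\end{lemma}

\begin{proof}
Let $t>0$. If the segment were $P$-short, then by Lemma \ref{tiles}(b) all tiles of level $s$ would be $P$-short, for all $s$ in an interval of infinite length. For such $s$, the points $x_s(\xi)$ would lie in one coset of $P$. This coset is $f_s(V)$-invariant, so the system would be bounded.

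Suppose that the segment lies in a translate of $Y_{t'}$ with $t'<0$. By Lemma \ref{tiles}(c) and the first statement, it has a subsegment which is essential both in $Y_t$ and in some $gY_s$ with $s<0$. Choose $b\in V$, hyperbolic in $T_+$, such that this subsegment has an essential overlap with its image under $f_t(b)$. By Lemma \ref{transverse}, $f_t(b)\in gf_s(V)g^{-1}$. So $\psi^{t-s}(b)$ is conjugate to an element of $V$, and the cyclic reduction of $f_{t-s}(b)$ has finite length. This contradicts Lemma \ref{growth} at time $t-s$.
\end{proof}

\subsection{End of the proof of Proposition \ref{all}}
Order the nonzero galaxies as follows: first the positive ones, then the negative ones, each by increasing absolute value. Let $Q_s^-$ be generated by $P$ and the sets $Y_r$ of all earlier galaxies, and let $Q_s^+=\langle Q_s^-,Y_s\rangle$. The union of these groups is convex and $\sigma$-internal.

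A segment of $Y_s$ is $Q_s^-$-long if and only if it is essential. Indeed, by Lemma \ref{tiles}(c), an inessential segment can be cut into finitely many parts, each $P$-short or simple of an earlier scale. Conversely, by Lemma \ref{long} and \eqref{decay}, an essential segment cannot be covered by finitely many $P$-short segments and segments of earlier pieces. By Lemma \ref{transverse}, we therefore have a layer for each nonzero galaxy, and (T1) holds. The cosets of $Q_s^-$ that meet $Y_s$ correspond to the points of the image of $Y_s$ in $\overline T_\pm$.

\medskip
(E1). The sets $Y_s$ and $Q_s^+$ are $\sigma$-internal uniformly in $s$. An element $g\in Q_s^+$ lies outside $Q_s^-$ exactly when $[1,g]$ contains an essential segment of a translate of $Y_s$. This is also a $\sigma$-internal condition.

(E2). Replace each piece in $S$ by its image in $\overline T_\pm$, and glue these trees along the coset vertices. Arc stabilizers are trivial by \eqref{L}.

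(E3). By Lemma \ref{tiles}(c), the segment $J$ contains a simple segment, hence an essential segment of a piece. This segment has an essential overlap with a nontrivial translate of itself.

(T3). An element fixing a bi-infinite geodesic of $S$ fixes an arc of the tree in (E2), so it is trivial. Suppose that a half of a line of the layer $s$ lies in a segment of the new convex group. Then a smaller half lies in a translate of a single segment $I\subset Y_t$, for some $t$. Cut any segment of this half into at most $C$ parts as in Lemma \ref{tiles}(c). The parts are $Q_s^+$-short, so the scale of a simple part is not later than $s$. Hence each part crosses at most two pieces of the layer $s$. But the half crosses infinitely many pieces, a contradiction.

(T2). Consider the points of $\overline T_\pm$ that are fixed by lifts of nonzero degree. By Theorem \ref{GL}(b), they include all points with nontrivial stabilizer. From each $V$-orbit of such points choose a point $y$, a lift $\gamma$ of degree $d\neq 0$ fixing it, and a time $r\in(s+\Z)\cap dM$. For the orbit of the fixed point of $\psi$, take $\gamma=\psi$. Let $\mathcal E_s$ consist of the elements $p_r(\gamma)$. The edge relations are
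\begin{equation}\label{edge}
p_r(\gamma)^{-1}f_r(v)\,p_r(\gamma)=\rho\gamma^{r/d}(v)\qquad(v\in V_y).
\end{equation}
By \eqref{prepared}, their right sides are values of good flows, so they lie in $K$. All other values $p_t(\beta)$ are expressed through $K$, $H_t$ and $\mathcal E_t$ by the identities
\begin{equation}\label{formal}
\begin{gathered}
p_{t+d}(\beta)=f_t(\psi^d\beta^{-1})p_t(\beta),\qquad p_t(a\beta a^{-1})=f_t(a)p_t(\beta)\rho(a)^{-1},\\
p_t(\beta^n)=p_t(\beta),\qquad p_t(\beta)=p_t(\alpha)\rho(\alpha^{t/d}\beta^{-t/d}).
\end{gathered}
\end{equation}
Here $a\in V$, and $\alpha,\beta$ are lifts of degree $d$ with the same fixed point. The new elementary flows are slow by Lemma \ref{slow}.

(T4). Since the groups $K_\Lambda$ are adapted, the new group is obtained from $K$ by adjoining the groups $H_s$ and the letters of $\mathcal E_s\setminus\{1\}$, subject only to \eqref{edge}. Let $\rho^\sigma$ be the internal homomorphism, in the target model, that equals $\sigma_*\rho$ on $V$. Define $\sigma_*$ on the new generators by replacing $\rho$ with $\rho^\sigma$ and each time $r$ with $\sigma(r)$. By \eqref{good}, $\sigma_*$ already acts by this rule on the values of the flows $\rho(\alpha^t\beta^{-t})$ in \eqref{prepared}. The identities \eqref{edge} and \eqref{formal} hold for every homomorphism in place of $\rho$. So $\sigma_*$ is well defined, and it acts by the same rule on every $p_t(\beta)$.

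\medskip
We have constructed an exponential step. After this step, the flow $f_t(v)=p_t(v\psi v^{-1})\rho(v)$ is a monomial for every $v\in V$. \hfill$\Box$

\section{Theorem A and its proof}

\noindent
{\bf Theorem A.} {\it Let $a_1,g_1,\dots,a_k,g_k\in\Aut(F)$, and let $u,v\in F^m$ be tuples. For $x\in\Z^k$, put $\Phi_x=a_1g_1^{x_1}\dots a_kg_k^{x_k}$. Then the sets
$$
\{x\in\Z^k\mid\Phi_x(u)=v\}\quad\text{and}\quad\{x\in\Z^k\mid\Phi_x(u)=cvc^{-1}\text{ for some }c\in F\}
$$
are $\Z$-semilinear. There is an algorithm which, given the rank of $F$ and the above data, writes each of them as a finite union of cosets.}

\begin{proof}
Let $E(x)$ be the formula defining one of the two sets.

\medskip
{\bf Claim 1.} If $x\in M^k$ satisfies $E$ and $\sigma:M\to M'$ is a specialization, then $\sigma(x)$ satisfies $E$.

\medskip
Let $\rho_i=a_1g_1^{x_1}\dots a_ig_i^{x_i}$, and let $\rho_i'$ be the automorphism of $\FF'$ defined in the same way from $\sigma(x)$. By induction on $i$, we construct a tower such that $\rho_i(F)\leqslant K$ and $\sigma_*\rho_i=\rho_i'$ on $F$. For $i=0$, take $K=F$. Given the tower for $i$, apply Proposition \ref{all} to the system $(F,g_{i+1},\rho_ia_{i+1})$. We get an extension in which the flows $z_t=\rho_ia_{i+1}g_{i+1}^t(w)$ are good for all $w\in F$. Comparing values at finite times shows that $z^\sigma_t=\rho'_ia_{i+1}g_{i+1}^t(w)$. Now \eqref{good} with $t=x_{i+1}$ completes the induction step.

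Thus $\sigma_*(\Phi_x(u))=\Phi_{\sigma(x)}(u)$ and $\sigma_*(v)=v$. If $\Phi_x(u)$ and $v$ are conjugate in $\FF$, then they are conjugate in $K$ by Lemma \ref{closed}(a). The claim follows.

\medskip
Call a coset in $\Z^k$, given by a base point and generators, {\it certified} if ZC proves that all its elements satisfy $E$.

\medskip
{\bf Claim 2.} Every $x\in M^k$ satisfying $E$ lies in the internal version of a certified coset.

\medskip
The subgroup of $M$ generated by $1,x_1,\dots,x_k$ is free abelian and contains $\Z$ as a pure subgroup. So it has a basis $1,y_1,\dots,y_d$, and $x=b_0+\sum y_ib_i$ with $b_0,\dots,b_d\in\Z^k$.

Let $y'_i\in M'$ have the same residue as $y_i$ modulo every positive $N\in\N$. We construct a specialization with $\sigma(y_i)=y'_i$. By saturation, the residue map $M'\to\widehat{\Z}$ is onto. Its kernel $D$ is divisible, so it has an additive section. Composing this section with the residue map of $M$, we get a homomorphism $\sigma_0:M\to M'$ that preserves residues. Since $1,y_1,\dots,y_d$ are independent, there is a homomorphism $\sigma_1:M\to D$ with $\sigma_1(1)=1-\sigma_0(1)$ and $\sigma_1(y_i)=y'_i-\sigma_0(y_i)$. Take $\sigma=\sigma_0+\sigma_1$.

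By Claim 1, $b_0+\sum y'_ib_i$ satisfies $E$. The second model was an arbitrary $\aleph_1$-saturated model of ZC, and every model has such an elementary extension. By compactness and completeness, there is a single $N$ such that ZC proves $E(b_0+\sum y'_ib_i)$ for all $y'_i$ having the same residues as $y_i$ modulo $N$. These points form the required coset. This proves Claim 2.

\medskip
The first model was also arbitrary. By Claim 2 and compactness, there are finitely many certified cosets $C_1,\dots,C_r$ such that
$$
\mathrm{ZC}\vdash\ \forall x\in\Z^k\ \bigl(E(x)\leftrightarrow x\in C_1\cup\dots\cup C_r\bigr).
$$
Every sentence of this form that is provable in ZC is true. The algorithm enumerates the theorems of ZC until it finds one.
\end{proof}

\section{Proofs of Theorem A$'$ and Corollaries B and C}

{\it Proof of Theorem A$'$.} The case $n\leqslant1$ is trivial. For $n\geqslant 2$, apply Theorem A with $u=v$ equal to a basis of $F_n$. The two sets are the solution sets of \eqref{main} in $\Aut(F_n)$ and in $\Out(F_n)$, respectively. \hfill$\Box$

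\medskip
{\it Proof of Corollary B.} By Theorem A$'$, each exponential equation can be translated effectively into an equivalent formula of Presburger arithmetic. Boolean combinations, equalities between variables and the conditions $x_i\geqslant0$ are expressible in this theory, and the theory is decidable. \hfill$\Box$

\medskip
{\it Proof of Corollary C.} The group $\Aut(F_n)$ embeds in $\Out(F_{n+1})$. By \cite{BFH}, a virtually solvable subgroup $A$ of $\Aut(F_n)$ therefore has a finitely generated abelian subgroup $\langle g_1,\dots,g_k\rangle$ of finite index. Every element of $A$ has the form $ag_1^{x_1}\dots g_k^{x_k}$, where $a$ belongs to a finite transversal. Apply Theorem A once for each $a$. \hfill$\Box$

\def\refname{REFERENCES}
\end{document}
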